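\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\title[Zero sets of sign-changing solutions]{Zero sets of sign-changing solutions for almost every Schr\"odinger operator with singular potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Orsina and Ponce proved that a nontrivial nonnegative solution of $-\Delta u+Vu=0$ with $V\in L^p$ vanishes only on a set of zero $W^{2,p}$ capacity. We obtain the counterpart for sign-changing solutions and almost every potential. Let $N\ge3$, $1\le p<\frac N2$, and let $V\in L^p$ be bounded from below. Add to $V$ a small random potential of any prescribed finite smoothness. Then, almost surely, every nontrivial solution at every energy is nonzero almost everywhere, and its zeros of infinite order have zero $W^{2,p}$ capacity (Newtonian capacity if $p=1$). The resulting bound $N-2p$ on their dimension is optimal. The Laplacian may be replaced by any symmetric uniformly elliptic operator in divergence form with bounded measurable coefficients. The proof uses neither Carleman estimates nor a frequency function.
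\end{abstract}

\maketitle

\section{Introduction and main result}

Let $u$ be a nontrivial solution of
\begin{equation}\label{eqSchr}
-\Delta u+Vu=0
\end{equation}
in a connected open subset of $\R^N$, $N\ge3$, with $V\in L^p$. How large can the zero set of $u$ be?

For $u\ge0$ this is well understood, even for supersolutions. There are no zeros when $p>\frac N2$. The zero set has zero Newtonian capacity when $p=1$, by a theorem of Ancona \cite{An}. It has zero $W^{2,p}$ capacity when $p>1$, by the theorem of Orsina and Ponce \cite{OP}, which answered a question of B\'enilan and Brezis \cite{BB}. See \cite{OP2,Kl} for more singular potentials.

A solution that changes sign may vanish on a hypersurface, as $u(x)=x_1$ does. The set that one can hope to be small in capacity is then the set of zeros of infinite order,
\[
Z_\infty(u)=\Big\{x:\ \liminf_{r\to0}\,r^{-m}\fint_{B(x;r)}|u|=0\ \text{ for every } m>0\Big\}.
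\]
For $p\ge\frac N2$, strong unique continuation holds by the theorem of Jerison and Kenig \cite{JK}. For $p<\frac N2$, equation \eqref{eqSchr} may have compactly supported solutions \cite{KN,KT2}. Solutions may also vanish on open sets when $V$ is bounded and the Laplacian is replaced by an operator with H\"older continuous coefficients \cite{Pl,Mi,Fi}.

We show that, for potentials bounded from below, the capacitary conclusion of \cite{An,OP} is restored by almost every small perturbation of the potential. No regularity of the leading coefficients is needed.

Let $\Omega\subset\R^N$ be open and let $Lu=-\Div(A\nabla u)$, where $A$ is a measurable symmetric matrix field with $\Lambda^{-1}I\le A\le\Lambda I$. A \emph{solution} of $Lu+qu=0$ is a real function $u\in W^{1,2}_{\rm loc}$ such that $qu\in L^1_{\rm loc}$ and the equation holds in the sense of distributions.

Fix $\kappa>0$ and a nonzero $\phi\in C_c^\infty((0,1)^N)$ with $0\le\phi\le1$. Let $\cD$ be the family of dyadic cubes $Q$ of side $\ell(Q)\le1$, and let $\phi_Q$ be $\phi$ transported to $Q$ by translation and dilation. Set
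\begin{equation}\label{eqW}
W_\xi=\sum_{Q\in\cD}\ell(Q)^\kappa\,\xi_Q\,\phi_Q ,
\end{equation}
where the $\xi_Q$ are independent and uniformly distributed in $[0,1]$. For every integer $k<\kappa$ we have $\|W_\xi\|_{C^k}\le C\|\phi\|_{C^k}$. Thus $W_\xi$ can be made as small as we wish in any given $C^k$ norm.

\begin{theorem}\label{thmMain}
Let $N\ge3$, $1\le p<\frac N2$, and let $V\in L^p_{\rm loc}(\Omega)$ be locally bounded from below. For almost every $\xi$ the following holds. If $\lambda\in\R$, if $\omega\subset\Omega$ is open and connected, and if $u\not\equiv0$ is a solution of
\begin{equation}\label{eqMain}
Lu+(V+W_\xi)u=\lambda u\quad\text{in }\omega,
\end{equation}
then
\begin{enumerate}[\rm(i)]
\item $u\ne0$ almost everywhere in $\omega$;
\item $Z_\infty(u)$ has zero $W^{2,p}$ capacity if $p>1$, and zero Newtonian capacity if $p=1$;
\item more precisely, $Z_\infty(u)\setminus\Sigma$ has Hausdorff dimension zero, where $\Sigma$ is the set of points $x$ such that $y\mapsto V(y)|x-y|^{2-N}$ is not integrable near $x$.
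\end{enumerate}
\end{theorem}

The exceptional set of $\xi$ does not depend on $\lambda$, $\omega$ or $u$. No boundary condition is imposed, so the solution may be chosen from an infinite dimensional space after $\xi$ is known.

For sets that are not compact, the $W^{2,p}$ capacity is understood as the Bessel capacity $C_{2,p}$. By (ii) and \cite[Theorem~5.1.13]{AH}, the dimension of $Z_\infty(u)$ is at most $N-2p$. We show in Section~\ref{secSharp} that this is optimal. When $V$ is bounded, $\Sigma$ is empty. Hence, for arbitrary measurable coefficients, solutions almost surely vanish to finite order outside a set of dimension zero.

Two consequences are worth stating separately.

\begin{corollary}\label{corBaire}
Let $V\in L^1_{\rm loc}(\Omega)$ be locally bounded from below. For every $W$ in a dense $G_\delta$ subset of $C^\infty(\Omega)$, conclusion {\rm(i)} holds with $W$ in place of $W_\xi$, for all $\lambda$, $\omega$ and $u$.
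\end{corollary}

\begin{corollary}\label{corNodal}
If $L=-\Delta$ in Theorem~\ref{thmMain}, then the zero set
$\{x:\lim_{r\to0}\fint_{B(x;r)}|u|=0\}$
is covered by countably many Lipschitz hypersurfaces and an $\cH^{N-1}$-null set.
\end{corollary}

Let us compare with earlier work. The classical theory of unique continuation asks for Lipschitz coefficients and for a scale invariant bound on the potential, in $L^{N/2}$ or in classes of Kato, Morrey or form bounded type \cite{JK,KT1,Sa,CS,KS}. See \cite{MZ} for recent quantitative results when $p>\frac N2$, and \cite{Hol} for scalar H\"older coefficients. Kinzebulatov and Shartser \cite{KS} ask whether unique continuation holds as soon as the self-adjoint Schr\"odinger operator is well defined. For locally integrable potentials bounded from below, Theorem~\ref{thmMain} says that it does almost surely. Moench \cite{Mo} proved strong unique continuation for Anderson operators in dimensions one and two. Chatzakou and Helffer \cite{CH} obtained Courant's nodal theorem for H\"older coefficients and generic potentials, by way of generic simplicity of the spectrum.

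The perturbation cannot be omitted from Theorem~\ref{thmMain}, in view of \cite{Mi,Fi}. We make no claim about an individual potential, even when $L=-\Delta$, and we do not claim that $Z_\infty(u)\setminus\Sigma$ is empty.

We now describe the proof. For $u\ge0$, Brezis and Ponce \cite{BP} deduce Ancona's theorem from a bound on the gradient of $\log(1+u/\delta)$ which is uniform in $\delta$. No such bound can hold when $u$ changes sign. Our substitute, for $|u|\le1$ and $v_T=\min\{-\log|u|,T\}$, is essentially
\begin{equation}\label{eqIntro}
\iint_{|x-y|\le R}\Big(v_T(y)-v_T(x)-C_0\log\frac TR\Big)^+\dif x\dif y\le CT^NR^{2N}.
\end{equation}
To see why this should hold, suppose that $|u(y)|\le e^{-n}|u(x)|$. A change of the potential near $x$ moves $u(y)$ by an amount proportional to $|u(x)|$. So this is an accident of probability about $e^{-n}$, up to powers of $T/R$. We show that such probabilities essentially multiply over separated pairs of points. On the other hand, at precision $e^{-T}$ there are only $\exp(CT^N)$ solutions. Hence the exponents $n$ add up to at most $CT^N$, for all solutions at once.

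Sections~\ref{secCount}--\ref{secLog} prove \eqref{eqIntro}. Section~\ref{secZero} shows, by a deterministic argument, that \eqref{eqIntro} controls the zero set. Some of the ideas come from elsewhere. Ding and Smart \cite{DS} used randomness to obtain unique continuation on $\mathbb Z^2$. Comparing entropy with small ball probabilities is usual in the theory of prevalence \cite{HSY}, and the use of B\'ezout's theorem for quantitative transversality goes back to Yomdin \cite{Yo}.

\section{Counting solutions}\label{secCount}

In Sections~\ref{secCount}--\ref{secZero} we work in a local setting, to which Theorem~\ref{thmMain} is reduced in Section~\ref{secProof}. A \emph{dyadic} number is an integer power of $2$. Fix $x_0\in\R^N$ and a dyadic $r_0$, and write $B_s=B(x_0;sr_0)$. In $B_2$ we consider the nonnegative potentials
\begin{equation}\label{eqLocal}
q_{\xi,\lambda}=V+b\,(\lambda+W_\xi),\qquad 0\le\lambda\le2K .
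\end{equation}
Here $K>0$, the function $b$ is measurable with $1\le b\le4$, and $0\le V\in L^1(B_2)$ is extended by zero. Let $\cS_\xi$ be the set of functions with $|u|\le1$ which solve $Lu+q_{\xi,\lambda}u=0$ in $B_2$ for some $\lambda\in[0,2K]$. Constants $c,C$ may depend on the fixed data, but not on $\xi$, $\lambda$, $u$ or the parameters $T$, $R$. We write $u_Q=\fint_Qu$.

We recall some standard facts, valid for $0\le q\in L^1$ with constants depending only on $N$ and $\Lambda$. If $Lu+qu=0$, then $L|u|\le0$ by Kato's inequality. So $|u|$ obeys the maximum principle, and the local boundedness and Caccioppoli estimates hold \cite[Chapter~8]{GT}:
\begin{equation}\label{eqMoser}
\sup_{B(x;r/2)}u^2+r^2\fint_{B(x;r/2)}\big(|\nabla u|^2+qu^2\big)\le C\fint_{B(x;r)}u^2 .
\end{equation}
By Rellich's theorem, $\{(\xi,u):u\in\cS_\xi\}$ is therefore compact in $[0,1]^{\cD}\times L^2(B_2)$. This gives the measurability of the events and suprema used below.

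For a ball $U$, let $G_q^U$ be the Green operator of the form
\[
\cE(u,w)=\int A\nabla u\cdot\nabla w+quw
\quad\text{on}\quad X_q(U)=W^{1,2}_0(U)\cap L^2(q\dif x).
\]
We omit $U$ when $U=B_2$. This operator preserves positivity, and $|G^U_qf|\le G^U_0|f|$. By \cite{LSW} and \cite[Theorem~1.1]{GW}, the kernel of $G_0^U$ satisfies
\begin{equation}\label{eqGreen}
\begin{aligned}
G_0^U(x,y)&\le C|x-y|^{2-N},\\
G_0^U(x,y)&\ge c|x-y|^{2-N}\quad\text{if }|x-y|\le\tfrac12\dist(y,\partial U).
\end{aligned}
\end{equation}

The first ingredient is an entropy bound. The exponent $N$ is essential for us. The proof is an adaptation of Li's argument \cite{Li} for counting harmonic functions of polynomial growth; see also \cite{CM}.

\begin{proposition}\label{propEntropy}
Let $0\le q\in L^1(B_2)$ and $T\ge1$. The set of solutions of $Lu+qu=0$ in $B_2$ with $|u|\le2$ contains an $e^{-T}$-net for the norm of $L^\infty(B_{3/2})$ with at most $\exp(CT^N)$ elements. The constant $C$ does not depend on $q$.
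\end{proposition}

\begin{proof}
By \eqref{eqMoser}, the solutions in $L^2(B_2)$ form a Hilbert space, and their restriction to $L^2(B_{7/4})$ is a compact operator. Let $\sigma_1\ge\sigma_2\ge\dots$ be its singular values. Assume that $\sigma_k>0$. For $\frac74\le s\le2$, let $\Gamma(s)$ be the Gram determinant in $L^2(B_s)$ of the first $k$ singular vectors. Then $\Gamma$ is nondecreasing, $\Gamma(2)=1$ and $\Gamma(\frac74)\ge\sigma_k^{2k}$.

Given $\frac74\le s<s+\delta\le2$, take a basis $u_1,\dots,u_k$ of their span which is orthonormal in $L^2(B_{s+\delta})$ and orthogonal in $L^2(B_s)$. Applying \eqref{eqMoser} to the unit vectors of the span, we get
\[
\sum_iu_i(x)^2\le C\dist(x,\partial B_{s+\delta})^{-N},
\qquad\text{whence}\qquad
\sum_i\int_{B_s}u_i^2\le C_1\delta^{1-N}.
\]
By the inequality between arithmetic and geometric means,
\[
\frac{\Gamma(s)}{\Gamma(s+\delta)}\le\Big(\frac{C_1\delta^{1-N}}{k}\Big)^k=e^{-k}
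\qquad\text{for }\delta=\Big(\frac{eC_1}k\Big)^{1/(N-1)}.
\]
Multiplying $\lfloor1/(4\delta)\rfloor$ such inequalities gives $\sigma_k\le C\exp(-ck^{1/(N-1)})$.

By \eqref{eqMoser} again, the norm of a solution in $L^\infty(B_{3/2})$ is controlled by its norm in $L^2(B_{7/4})$. Up to an error $e^{-T}/4$, we may thus replace $u$ by its projection on the first $CT^{N-1}$ singular vectors. A fixed ball in that space is covered by $(Ce^T)^{CT^{N-1}}$ balls of radius $ce^{-T}$, and the conclusion follows.
\end{proof}

\section{Response of a solution to the potential}\label{secResponse}

In this section we show that, by changing the potential near points $x_i$, one can move the values of a solution near points $y_i$ almost independently of each other.

For dyadic $R\le1$, let
\[
\Theta_R=\Big\{x\in B_1:\ \int_{B(x;2DR)}\frac{V(z)}{|x-z|^{N-2}}\dif z\le\eta\ \text{ and }\ \mathcal MV(x)\le R^{-4}\Big\}.
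\]
Here $\mathcal M$ is the centered maximal function, and the constants $\eta>0$ and $D\ge8$ are chosen below. A finite family of pairs $(x_i,y_i)$ is \emph{admissible} if $x_i,y_i\in\Theta_R$, if $R^2\le|x_i-y_i|\le R$, and if the balls $B(x_i;DR)$ are disjoint. We always take $R$ so small that these balls lie in $B_{3/2}$. Given also a dyadic $T\ge2$, we use three smaller scales:
\begin{equation}\label{eqScales}
\rho=(R/T)^{N+1},\qquad \ell=(R/T)^{N+2},\qquad\epsilon=e^{-T}\rho .
\end{equation}

\begin{proposition}\label{propJacobian}
There exist $\eta$, $D$, $R_0$ and $c>0$ with the following property. Let $R\le R_0$ and let $(x_i,y_i)_{1\le i\le m}$ be admissible. Let $Q_i\subset B(x_i;2\rho)$ be dyadic cubes of side $\ell$, and let $w$ be a bounded function with
\begin{equation}\label{eqFlat}
w_{Q_i}\ne0,\qquad\fint_{Q_i}|w-w_{Q_i}|\le4R^{1/2}|w_{Q_i}|.
\end{equation}
For $q$ of the form \eqref{eqLocal}, set
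\[
J_{ik}=\fint_{B(y_i;\epsilon)}G_q(b\,\phi_{Q_k}w).
\]
Then, for any numbers $n_i\ge0$, there is a nonempty $S\subset\{1,\dots,m\}$ such that
\[
\sum_{i\in S}n_i\ge\frac15\sum_{i=1}^mn_i
\qquad\text{and}\qquad
\big|\det(J_{ik})_{i,k\in S}\big|\ge64^{-m}\prod_{i\in S}\big(c\,\ell^N|w_{Q_i}|\big).
\]
\end{proposition}

The matrix $J$ need not be diagonally dominant, because the Green function decays slowly. After normalization, however, it differs from the identity by a matrix whose trace norm is a small multiple of $m$. The next lemma shows that this is enough.

\begin{lemma}\label{lemMinor}
Let $e_i,e_i'$, $1\le i\le m$, be vectors in a real Hilbert space with $\|e_i\|\,\|e_i'\|\le\theta:=10^{-4}$. Set $\Delta(S)=\det(\delta_{ik}+\langle e_k,e_i'\rangle)_{i,k\in S}$. For any $n_i\ge0$ there is a nonempty $S$ with $\sum_{i\in S}n_i\ge\frac15\sum_{i=1}^mn_i$ and $|\Delta(S)|\ge64^{-m}$.
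\end{lemma}

\begin{proof}
The polynomial $\Phi(\zeta)=\det\big(I+\sum_i\zeta_i\,e_i\otimes e_i'\big)$ is affine in each variable. Its value at the indicator of $S$ is $\Delta(S)$. For complex $\zeta$, the trace norm bound for determinants gives $|\Phi(\zeta)|\le\exp(\theta\sum_i|\zeta_i|)$.

Let $S$ and $F$ be disjoint sets with $|S|\le|F|=n$ and $|\Delta(S)|\ge8^{1-n}$. We claim that
\begin{equation}\label{eqStep}
\Delta^*:=\max\big\{|\Delta(S\cup F')|:\ F'\subset F,\ |F'|\ge n/2\big\}\ge8^{1-2n}.
\end{equation}
Fix $\zeta_i=1$ on $S$ and $\zeta_i=0$ outside $S\cup F$, and expand
\[
\Phi=\sum_{E\subset F}c_E\prod_{i\in E}(\zeta_i-1),\qquad
c_E=\sum_{E'\subset E}(-1)^{|E'|}\Delta\big(S\cup(F\setminus E')\big).
\]
If $|E|\le n/2$, then $|c_E|\le2^n\Delta^*$. If $|E|>n/2$, Cauchy's estimate on the circles $|\zeta_i-1|=1/\theta$, $i\in E$, gives $|c_E|\le e^{2\theta n}(e\theta)^{|E|}\le32^{-n}$. Taking $\zeta_i=0$ on $F$, we find
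\[
|\Delta(S)|\le4^n\Delta^*+16^{-n},
\]
which implies \eqref{eqStep}.

Order the indices so that $n_1\ge n_2\ge\dots$. Add at most $m$ indices with $e_i=e_i'=0$ and $n_i=0$, so that the index set is a union of blocks $F_k=\{2^k,\dots,2^{k+1}-1\}$, $k\ge0$. The new indices do not affect $\Delta$. Starting from $\Delta(\emptyset)=1$, apply \eqref{eqStep} to $F_0,F_1,\dots$ in turn. We obtain a set $S$ which contains at least half of each block and satisfies $|\Delta(S)|\ge8^{-2m}$. Finally, $1\in S$ and $\sum_{F_{k+1}}n_i\le4\sum_{S\cap F_k}n_i$ for each $k$. This gives the factor $\frac15$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propJacobian}]
Let $R_i=|x_i-y_i|$, $U_i=B(x_i;DR_i)$ and $\psi_i=b\,\phi_{Q_i}$. Define
\[
g_i=\frac{\chi_{B(y_i;\epsilon)}}{|B(y_i;\epsilon)|},\qquad
f_i^0=\frac{\psi_i}{\int\psi_i},\qquad f_i=f_i^0\,\frac{w}{w_{Q_i}}.
\]
Then $\int\psi_i\ge c\ell^N$, and $\|f_i-f_i^0\|_{L^1}\le CR^{1/2}$ by \eqref{eqFlat}. Note that $\epsilon\le\rho\le R^2R_i$.

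We first show that
\begin{equation}\label{eqDiagonal}
d_i:=\int f_i\,G_q^{U_i}g_i\ge cR_i^{2-N},
\end{equation}
with $c$ independent of $D$. The resolvent identity and \eqref{eqGreen} give
\[
d_i\ge(c-CR^{1/2})R_i^{2-N}-\int_{U_i}q\,(G_0^{U_i}f_i^0)(G_0^{U_i}g_i).
\]
We have $G_0^{U_i}g_i(z)\le C|z-y_i|^{2-N}$ and $G_0^{U_i}f_i^0\le C\ell^{2-N}$ in $U_i$. Outside $B(x_i;4\rho)$ we also have $G_0^{U_i}f_i^0(z)\le C|z-x_i|^{2-N}$. Every $z$ is at distance at least $R_i/2$ from one of $x_i$, $y_i$. So the last integral is at most
\[
CR_i^{2-N}\Big(\int_{U_i}\frac{q\dif z}{|z-x_i|^{N-2}}+\int_{U_i}\frac{q\dif z}{|z-y_i|^{N-2}}+\ell^{2-N}\int_{B(x_i;4\rho)}q\Big).
\]
Since $q\le V+C$, $x_i,y_i\in\Theta_R$ and $\ell^{2-N}\rho^N\le R^{N+4}$, the parenthesis is at most $C(\eta+D^2R^2+R^N)$. We fix $\eta$ small. Then \eqref{eqDiagonal} holds once $R_0$ is small in terms of $D$.

Next, let $\widetilde Gf$ be the $\cE$-orthogonal projection of $G_qf$ on the orthogonal complement of $\bigoplus_iX_q(U_i)$ in $X_q(B_2)$. Suppose that $f$ is bounded and supported in $B(x_i;2R_i)$. Then $\widetilde Gf=G_qf-G_q^{U_i}f$. This function solves the homogeneous equation in $U_i$ and has the same trace on $\partial U_i$ as $G_qf$. By the maximum principle and \eqref{eqGreen},
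\[
\cE(\widetilde Gf,\widetilde Gf)=\int f\,\widetilde Gf\le C(DR_i)^{2-N}\|f\|_{L^1}^2 .
\]
By \eqref{eqDiagonal}, the vectors $e_i=d_i^{-1/2}\widetilde Gf_i$ and $e_i'=d_i^{-1/2}\widetilde Gg_i$ therefore have squared $\cE$-norm at most $CD^{2-N}$. We fix $D$ so that this is at most $10^{-4}$. Since
\[
\frac{J_{ik}}{w_{Q_k}\int\psi_k}=\int g_i\,G_qf_k=(d_id_k)^{1/2}\big(\delta_{ik}+\cE(e_k,e_i')\big)
\]
and $d_i\ge c$, the conclusion follows from Lemma~\ref{lemMinor}.
\end{proof}

\section{A logarithmic estimate}\label{secLog}

We now give the precise form of \eqref{eqIntro}. For $u\in\cS_\xi$, set
\[
v=-\log|u|\in[0,+\infty],\qquad v_T=\min\{v,T\}.
\]

\begin{proposition}\label{propLog}
There exist $C_0,C\ge1$ such that, for almost every $\xi$, there is $R_\xi\in(0,1)$ with the following property. For every dyadic $R\le R_\xi$, every real $T\ge2$ and every $u\in\cS_\xi$,
\begin{equation}\label{eqLog}
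\int_{\Theta_R}\int_{\Theta_R\cap B(x;R)}\big(v_T(y)-v_T(x)-H\big)^+\dif y\dif x\le CT^NR^{2N},
\end{equation}
where $H=C_0\log(T/R)$.
\end{proposition}

We need two lemmas. The first one finds the cubes $Q_i$ required in Proposition~\ref{propJacobian}.

\begin{lemma}\label{lemSource}
Let $T\ge2$ and $R$ be dyadic, with $R$ small, and let $\rho,\ell$ be as in \eqref{eqScales}. Let $u\in\cS_\xi$ and $x\in B_1$ satisfy $\|u\|_{L^\infty(B(x;\rho))}\ge e^{-s}$ with $s\le T$. Then there is a dyadic cube $Q\subset B(x;2\rho)$ of side $\ell$ such that
\begin{equation}\label{eqSource}
|u_Q|\ge c_1e^{-s},\qquad\fint_Q|u-u_Q|\le R^{1/2}|u_Q|,
\end{equation}
where $c_1>0$ is a constant.
\end{lemma}

\begin{proof}
Let $r=\rho/T$, so that $\ell=Rr$. The numbers $M_k=\|u\|_{L^\infty(B(x;\rho+kr))}$, $0\le k\le T$, lie in $[e^{-T},1]$. Hence $M_{k+1}\le eM_k$ for some $k<T$. Take $z\in B(x;\rho+kr)$ with $\|u\|_{L^\infty(B(z;r/8))}\ge M_k$. By \eqref{eqMoser},
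\[
\int_{B(z;r/4)}u^2\ge cr^NM_k^2,\qquad\int_{B(z;r/2)}|\nabla u|^2\le Cr^{N-2}M_k^2 .
\]
Apply Poincar\'e's inequality in the dyadic cubes of side $\ell$ which meet $B(z;r/4)$. This gives
\[
\sum_Q\int_Q\big(u_Q^2-R^{-1}|u-u_Q|^2\big)\ge(c-CR)\,r^NM_k^2 .
\]
So one of these cubes satisfies $u_Q^2\ge R^{-1}\fint_Q|u-u_Q|^2+c_1^2M_k^2$.
\end{proof}

The second lemma turns a lower bound on a Jacobian into a small ball estimate.

\begin{lemma}\label{lemBall}
Let $F_1,\dots,F_m$ be holomorphic and bounded by $4$ in the polydisc $\{\zeta\in\mathbb C^m:|\zeta_i|<4\}$, and real at real points. Let $M\ge m$ and $\alpha_1,\dots,\alpha_m,\gamma\ge e^{-M}$. Then the set
\[
E=\big\{\zeta\in[0,1]^m:\ |F_i(\zeta)|\le\alpha_i\text{ for all }i,\ \ |\det F'(\zeta)|\ge\gamma\big\}
\]
has measure at most $(CM)^{2m}\gamma^{-1}\prod_i\alpha_i$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of $F$ at $0$ of total degree $d\ge1$. Then $|F_i-P_i|\le4\cdot2^{-d}$ in the polydisc of radius $2$. By Cauchy's estimate, the first derivatives of $F_i-P_i$ obey the same bound in $[0,1]^m$. There we thus have
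\[
|\det F'-\det P'|\le m!\,m\,6^m2^{-d}.
\]
For a suitable $d\le CM^2$, it follows that $|P_i|\le2\alpha_i$ and $|\det P'|\ge\gamma/2$ in $E$. By B\'ezout's theorem \cite[Section~11.5]{BCR}, an equation $P(\zeta)=y$ has at most $d^m$ nondegenerate solutions. The area formula then gives $\frac\gamma2|E|\le d^m\prod_i(4\alpha_i)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propLog}]
The quantity $(v_T(y)-v_T(x))^+$ is nondecreasing in $T$. Doubling $C_0$ at the end, we may therefore assume that $T$ is dyadic. We may also assume that $T\ge\log(1/R)$, since otherwise the integrand vanishes. Throughout, $R$ is smaller than a suitable constant. Set
\[
u^\epsilon(x)=\fint_{B(x;\epsilon)}u,\qquad\tilde v=\min\{-\log|u^\epsilon|,T\}.
\]

Fix an admissible family $(x_i,y_i)$. It has at most $CR^{-N}$ members. A \emph{pattern of size $m\ge1$} consists of a set $I$ of $m$ indices and, for each $i\in I$, of integers $0\le s_i\le t_i\le T$ and a dyadic cube $Q_i\subset B(x_i;2\rho)$ of side $\ell$. There are at most $(T/R)^{Cm}$ such patterns. We say that the pattern \emph{occurs} for $\xi$ if some $u\in\cS_\xi$ satisfies, for every $i\in I$,
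\begin{equation}\label{eqOccurs}
|u^\epsilon(y_i)|\le e^{-t_i}\quad\text{and}\quad\text{\eqref{eqSource} with }Q=Q_i,\ s=s_i .
\end{equation}

\begin{claim}\label{claimPattern}
A given pattern of size $m$ occurs with probability at most
\[
e^{CT^N}(T/R)^{Cm}\exp\Big(-\frac15\sum_{i\in I}(t_i-s_i)\Big).
\]
\end{claim}

\begin{proof}[Proof of the claim]
We condition on all coordinates of $\xi$ except $\zeta=(\xi_{Q_i})_{i\in I}$. Let $\xi^0$ be $\xi$ with these coordinates replaced by $0$. Put
\[
\vartheta=Re^{-T}\ge e^{-2T},\qquad w_\zeta=\ell^\kappa\,b\sum_{i\in I}\zeta_i\phi_{Q_i}.
\]
Consider a multiple $\lambda'\in[0,2K]$ of $\vartheta$, and set $q_0=q_{\xi^0,\lambda'}$. Consider also an element $\bar u$ of the $\vartheta$-net given by Proposition~\ref{propEntropy} for $q_0$. There are at most $e^{CT^N}$ pairs $(\lambda',\bar u)$, and they do not depend on $\zeta$.

For complex $\zeta$ with $|\zeta_i|<4$, the operator $f\mapsto G_{q_0}(w_\zeta f)$ has norm at most $C\ell^\kappa\le\frac12$ on $L^\infty(B_{3/2})$. We may thus define
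\[
u_\zeta=(\mathrm{Id}+G_{q_0}w_\zeta)^{-1}\bar u,\qquad F_i(\zeta)=\fint_{B(y_i;\epsilon)}u_\zeta .
\]
The functions $F_i$ are holomorphic and bounded by $4$. For $\zeta\in[0,1]^I$ we have $q_0+w_\zeta=q_{\xi,\lambda'}$, and the resolvent identity gives
\begin{equation}\label{eqDerivative}
\partial_kF_i(\zeta)=-\ell^\kappa\fint_{B(y_i;\epsilon)}G_{q_{\xi,\lambda'}}(b\,\phi_{Q_k}u_\zeta).
\end{equation}

Suppose that the pattern occurs at $\zeta$, with a solution $u$ for the potential $q=q_{\xi,\lambda}$. Choose $\lambda'$ with $|\lambda-\lambda'|\le\vartheta$. The function $u+G_{q_0}((q-q_0)u)$ is a solution for the potential $q_0$, and it is bounded by $2$. Choose $\bar u$ within $\vartheta$ of it. Then $(\mathrm{Id}+G_{q_0}w_\zeta)u$ is within $C\vartheta$ of $\bar u$, and so
\[
\|u-u_\zeta\|_{L^\infty(B_{3/2})}\le CRe^{-T}.
\]
By \eqref{eqOccurs}, it follows that $|F_i(\zeta)|\le2e^{-t_i}$, that $|(u_\zeta)_{Q_i}|\ge\frac{c_1}2e^{-s_i}$, and that $u_\zeta$ satisfies \eqref{eqFlat}. Apply Proposition~\ref{propJacobian} with $w=u_\zeta$ and $n_i=t_i-s_i$. By \eqref{eqDerivative}, there is a nonempty $S\subset I$ with $\sum_Sn_i\ge\frac15\sum_In_i$ and
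\[
\big|\det(\partial_kF_i(\zeta))_{i,k\in S}\big|\ge\gamma:=64^{-m}\prod_{i\in S}\big(c\,\ell^{N+\kappa}e^{-s_i}\big).
\]

Now fix $\lambda'$, $\bar u$, $S$ and the variables $\zeta_i$ with $i\notin S$. Lemma~\ref{lemBall} applies in the remaining variables with $M=(T/R)^C$. It shows that the set where the last inequality holds and $|F_i|\le2e^{-t_i}$ for $i\in S$ has measure at most $(T/R)^{Cm}\exp(-\sum_Sn_i)$. The claim follows from Fubini's theorem after summing over $\lambda'$, $\bar u$ and $S$.
\end{proof}

Consider the random variable
\[
Y=\sup_{u\in\cS_\xi}\sum_i\big(\tilde v(y_i)-\tilde v(x_i)-H\big)^+ ,
\]
with $C_0$ so large that $H\ge2$. Given $u$, let $I$ be the set of indices with a positive term. For $i\in I$, put $s_i=\lceil\tilde v(x_i)\rceil$ and $t_i=\lfloor\tilde v(y_i)\rfloor$. Then $s_i\le t_i$, $|u^\epsilon(x_i)|\ge e^{-s_i}$ and $|u^\epsilon(y_i)|\le e^{-t_i}$. If $I\ne\emptyset$, Lemma~\ref{lemSource} completes these data to a pattern which occurs, and the sum is at most $\sum_I(t_i-s_i+2-H)$. By Claim~\ref{claimPattern},
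\[
\mathbb E\,e^{Y/5}\le1+e^{CT^N}\sum_{m\ge1}\big((T/R)^Ce^{-H/5}\big)^m,
\]
where $C$ does not depend on $C_0$. We fix $C_0$ so large that the series is at most $1$. Then
\begin{equation}\label{eqMoment}
\mathbb E\,e^{Y/5}\le e^{CT^N}.
\end{equation}

It remains to average over admissible families. For $a\in[0,2DR)^N$ and $R^2\le|a'|\le R$, consider the pairs $(x,x+a')$ with $x\in a+2DR\,\mathbb Z^N$ and both points in $\Theta_R$. They form an admissible family. Let $\overline Y$ be the mean of the corresponding variables $Y$ over $(a,a')$. By Jensen's inequality, $\overline Y$ also satisfies \eqref{eqMoment}. Hence $\mathbb P(\overline Y>C_2T^N)\le e^{-T}$ for some constant $C_2$. These probabilities are summable over dyadic $R\le1$ and dyadic $T\ge\max\{2,\log(1/R)\}$. By the Borel--Cantelli lemma, almost surely $\overline Y\le C_2T^N$ for all small $R$ and all such $T$.

This proves \eqref{eqLog} with $\tilde v$ in place of $v_T$, and with the integration restricted to $|x-y|\ge R^2$. The remaining pairs contribute at most $CTR^{2N}$. Finally, $t\mapsto\min\{-\log|t|,T\}$ is $e^T$-Lipschitz, so \eqref{eqMoser} gives
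\[
\|v_T-\tilde v\|_{L^1(B_1)}\le Ce^T\epsilon\le CR^N .
\]
Replacing $\tilde v$ by $v_T$ thus changes the integral by at most $CR^{2N}$.
\end{proof}

\section{From the logarithmic estimate to the zero set}\label{secZero}

In this section we fix $\xi$ as in Proposition~\ref{propLog}, and $u\in\cS_\xi$.

\begin{proposition}\label{propMeasure}
Either $u=0$ almost everywhere in $B_1$, or $u\ne0$ almost everywhere in $B_1$.
\end{proposition}

\begin{proposition}\label{propDimension}
In the second case, $(Z_\infty(u)\cap B_1)\setminus\Sigma$ has Hausdorff dimension zero.
\end{proposition}

For dyadic $R\le R_\xi$ and $T\ge2$, define a measure by
\[
\beta_{T,R}(E)=T^{-N}R^{-2N}\int_{E\cap\Theta_R}\int_{\Theta_R\cap B(y;R)}\big(v_T(z)-v_T(y)-H\big)^+\dif z\dif y .
\]
By \eqref{eqLog}, its total mass is at most $C$. The next lemma is a nonlocal form of De Giorgi's isoperimetric lemma. It says that $v$ cannot pass from a level $t$ to a level $T$ without either jumping or taking intermediate values on a set of definite size.

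\begin{lemma}\label{lemBand}
Let $P\subset B_1$ be a ball of dyadic radius $r$. Let $n\ge1$ be dyadic, with $R=2r/n\le R_\xi$. Let $T\ge2$ and $t\le T-2H$. Assume that $P\cap\{v\le t\}$ and $P\cap\{v\ge T\}$ both have measure at least $\sigma|P|>0$, and that
\begin{equation}\label{eqFewBad}
n\,|P\setminus\Theta_R|\le2^{-N-2}\sigma^2|P|.
\end{equation}
Then
\[
T-t\le C\sigma^{-2}\Big(nH\,\frac{|P\cap\{t<v<T\}|}{|P|}+n^{1-N}T^N\beta_{T,R}(P)\Big).
\]
\end{lemma}

\begin{proof}
Let $(y,z)$ be uniformly distributed in $P\times P$, and let $y_k=y+\frac kn(z-y)$ for $0\le k\le n$. Each $y_k$ has density at most $2^N/|P|$. By \eqref{eqFewBad}, with probability at least $\sigma^2/2$ we have $v(y)\le t$, $v(z)\ge T$ and $y_k\in\Theta_R$ for all $k$.

On this event, the increments of $\max\{v_T,t\}$ along $y_0,\dots,y_n$ add up to $T-t$. Let $\chi$ be the indicator of $\{t<v<T\}$. Each increment is at most
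\[
H\big(\chi(y_k)+\chi(y_{k+1})\big)+2\big(v_T(y_{k+1})-v_T(y_k)-H\big)^+ .
\]
Indeed, if $\chi$ vanishes at both points, the increment is either nonpositive or equal to $T-t\ge2H$.

We sum over $k$ and integrate over the event. The linear map $(y,z)\mapsto(y_k,y_{k+1})$ has Jacobian $n^{-N}$, and $|y_{k+1}-y_k|<R$. So the second terms contribute at most $2n^{N+1}|P|^{-2}T^NR^{2N}\beta_{T,R}(P)$. Since $R=2r/n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propMeasure}]
Suppose that neither alternative holds. Then there is $\sigma>0$ such that, for all large $i$, both $\{v\le2^{i-1}\}$ and $\{v\ge2^i\}$ fill a proportion at least $\sigma$ of $B_1$.

Apply Lemma~\ref{lemBand} with $P=B_1$, $T=2^i$, $t=T/2$ and $n=\nu T$, where $\nu$ is a fixed dyadic number. By Chebyshev's inequality and the maximal theorem, $|B_1\setminus\Theta_R|\le CR^2$. So \eqref{eqFewBad} holds for large $i$. Also $H\le2C_0i$ for large $i$. We obtain
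\[
1\le C\sigma^{-2}\big(\nu\,i\,|B_1\cap\{2^{i-1}<v<2^i\}|+\nu^{1-N}\big).
\]
Choose $\nu$ so large that the last term can be absorbed. The disjoint sets $B_1\cap\{2^{i-1}<v<2^i\}$ then have measure at least a fixed multiple of $1/i$ for all large $i$. This is impossible.
\end{proof}

To repeat this argument at small scales, we need $\Theta_R$ to fill most of the small balls around a point.

\begin{lemma}\label{lemGood}
Let $x\in B_1\setminus\Sigma$. As $r$, $R$ and $R^2/r$ tend to zero,
\[
|B(x;r)\setminus\Theta_R|=o(1)\min\{1,R/r\}\,r^N .
\]
\end{lemma}

\begin{proof}
The function $\varsigma(s)=\int_{B(x;s)}V(z)|x-z|^{2-N}\dif z$ is bounded and tends to zero with $s$. Moreover, $\int_{B(x;s)}V\le s^{N-2}\varsigma(s)$.

Consider the mean over $B(x;r)$ of the integral in the definition of $\Theta_R$. If $R\le r$, it is at most $C(R/r)^2\varsigma(3Dr)$ by Fubini's theorem. If $R\ge r$, it is at most $\varsigma(3DR)$, because the kernel is superharmonic. Chebyshev's inequality then takes care of the first condition defining $\Theta_R$.

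For $y\in B(x;r)$ and $s\ge r$, we eventually have $\fint_{B(y;s)}V\le C(\sup\varsigma)\,r^{-2}\le R^{-4}$. By the maximal theorem, the second condition thus fails in $B(x;r)$ only on a set of measure at most
\[
CR^4\int_{B(x;2r)}V\le C(R^2/r)^2\varsigma(2r)\,r^N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propDimension}]
Fix $0<\tau\le\frac14$. We construct a set of dimension at most $4N\tau$ which contains $(Z_\infty(u)\cap B_1)\setminus\Sigma$. Constants may now depend on $\tau$, and the meaning of ``large $j$'' may also depend on the point $x\in B_1\setminus\Sigma$.

Let $P_j=B(x;2^{-j})$, and let $\mu_j$ be a median of $v$ in $P_j$. It is finite for large $j$. Set $t_i=2^{\tau i}$ and
\[
i_j=\min\{i\ge j:t_{i-1}\ge\mu_j\},\qquad I_j=\{i:i_j\le i\le i_{j+1}-2\},\qquad a_j=\sum_{i\in I_j}\frac1i .
\]
Comparing the sum with an integral, we have
\begin{equation}\label{eqRecursion}
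i_{j+1}\le e^{a_j}\,i_j+1 .
\end{equation}

If $i\in I_j$, then $\mu_j\le t_{i-1}$ and $t_i<\mu_{j+1}$. So $\{v\le t_{i-1}\}$ and $\{v\ge t_i\}$ both fill a proportion at least $2^{-N-1}$ of $P_j$. Given $\nu\in[2^{-\tau j},2^j]$, let $n$ be the least dyadic number such that $n\ge\nu t_i$, and let $R_{ij}=2^{1-j}/n$. For $T=t_i$ and $R=R_{ij}$ we have $H\le3C_0i$, since $i\ge j$. By Lemma~\ref{lemGood}, all the assumptions of Lemma~\ref{lemBand} hold for large $j$, uniformly in $i\in I_j$ and $\nu$. Dividing its conclusion by $i\,t_i$, we get
\[
\frac1i\le C\Big(\nu\,\frac{|P_j\cap\{t_{i-1}<v<t_i\}|}{|P_j|}+\nu^{1-N}\frac{\beta_{t_i,R_{ij}}(P_j)}{i}\Big).
\]
Summing over $i\in I_j$ gives
\begin{equation}\label{eqSum}
a_j\le C\nu+C\nu^{1-N}\sum_{i\in I_j}\frac{\beta_{t_i,R_{ij}}(P_j)}{i}.
\end{equation}

We improve the bound on $\mu_j$ in three steps. We shall use the following covering fact. If $\alpha$ is a finite measure, the set $\{x:\alpha(B(x;r))\ge s\}$ is covered by at most $\alpha(\R^N)/s$ balls of radius $2r$.

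\begin{claim}\label{claimOne}
For every $x\in B_1\setminus\Sigma$, we have $i_{j+1}\le e^{j^2}$ for large $j$.
\end{claim}

\begin{proof}[Proof of the claim]
The sum in \eqref{eqSum} is at most $Ca_j$. Taking for $\nu$ a large constant, we get $a_j\le C$. By \eqref{eqRecursion}, $i_j$ grows at most exponentially.
\end{proof}

\begin{claim}\label{claimTwo}
Outside a further set of dimension at most $N\tau$, we have $\mu_j\le2^{2\tau j}$ for large $j$.
\end{claim}

\begin{proof}[Proof of the claim]
Take $\nu=2^{-\tau j}$. The measure
\[
\alpha_j=\sum_{j\le i\le e^{j^2}}\frac{\beta_{t_i,R_{ij}}}{i}
\]
does not depend on $x$ and has mass at most $Cj^2$. The points with $\alpha_j(P_j)\ge\nu^N$ are thus covered by $Cj^22^{N\tau j}$ balls of radius $2^{1-j}$. Those for which this happens for infinitely many $j$ form a set of dimension at most $N\tau$.

At any other point of $B_1\setminus\Sigma$, Claim~\ref{claimOne} and \eqref{eqSum} give $a_j\le C2^{-\tau j}$ for large $j$. The series $\sum a_j$ then converges, and \eqref{eqRecursion} yields $\limsup i_j/j\le1$. Since $\mu_j\le t_{i_j}$, the claim follows.
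\end{proof}

\begin{claim}\label{claimThree}
Outside a further set of dimension at most $4N\tau$, we have $\mu_k\le Ck$ for large $k$.
\end{claim}

\begin{proof}[Proof of the claim]
Given $k$, let $j=\lfloor(1-\tau)k\rfloor$, $R=2^{1-j}$ and $T=2^{2\tau k}$. Then $H\le2C_0k$. By Claim~\ref{claimTwo}, $\mu_k\le T$ for large $k$. Since $R^22^k\to0$, Lemma~\ref{lemGood} applies to both $P_j$ and $P_k$. For large $k$, the sets
\[
P_j\cap\Theta_R\cap\{v\le\mu_j\}\quad\text{and}\quad P_k\cap\Theta_R\cap\{v\ge\mu_k\}
\]
therefore fill at least a quarter of $P_j$ and of $P_k$, respectively. If $\mu_k\ge\mu_j+H+1$, the integrand defining $\beta_{T,R}$ is at least $1$ on their product. In that case,
\[
\beta_{T,R}(P_j)\ge c\,T^{-N}2^{-N(k-j)}\ge c\,2^{-3N\tau k}.
\]
The points satisfying the last inequality are covered by $C2^{3N\tau k}$ balls of radius $2^{1-j}$. Those which satisfy it for infinitely many $k$ form a set of dimension at most $3N\tau/(1-\tau)\le4N\tau$. At the remaining points,
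\[
\mu_k\le\mu_{\lfloor(1-\tau)k\rfloor}+3C_0k\quad\text{for large }k .
\]
Iterating this inequality proves the claim.
\end{proof}

Wherever Claim~\ref{claimThree} applies, we have $\fint_{P_k}|u|\ge\frac12e^{-\mu_k}\ge\frac12e^{-Ck}$ for all large $k$. Such a point is not in $Z_\infty(u)$. Since $\tau$ is arbitrary, the proposition is proved.
\end{proof}

\section{Proof of Theorem~\ref{thmMain} and of its corollaries}\label{secProof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Consider the countable family of triples $(x_0,r_0,K)$ such that $x_0$ is rational, $r_0$ is dyadic, $K$ is a positive integer, and
\[
B_2\Subset\Omega,\qquad V\ge-K\ \text{in }B_2,\qquad 2K\|G_01\|_{L^\infty}\le\tfrac12 .
\]
By \eqref{eqGreen}, the last condition holds when $Kr_0^2$ is small. The function $h=\sum_{k\ge0}(2KG_0)^k1$ satisfies $1\le h\le2$ and $Lh=2Kh$ in $B_2$.

A solution $u$ of \eqref{eqMain} is locally bounded, by Kato's inequality and the lower bound on $V$. Assume that $B_2\Subset\omega$ and $|\lambda|\le K$, and let $\tilde u=u/h$. For $\varphi\in C_c^\infty(B_2)$, test the equation of $u$ with $h\varphi$ and the equation of $h$ with $u\varphi$, and subtract. We find
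\[
-\Div(h^2A\nabla\tilde u)+\big[h^2(V+K)+h^2\big((K-\lambda)+W_\xi\big)\big]\tilde u=0\quad\text{in }B_2 .
\]
This is the setting \eqref{eqLocal}, with data $h^2A$, $h^2(V+K)$ and $b=h^2$ that depend only on the triple. A positive multiple of $\tilde u$ belongs to $\cS_\xi$. The sets $\{u=0\}$, $Z_\infty(u)$ and $\Sigma$ are unchanged in $B_2$.

Almost surely, Proposition~\ref{propLog} holds for all triples. Fix such a $\xi$, and let $\lambda$, $\omega$, $u$ be as in the statement. The balls $B_1$ of the triples with $B_2\Subset\omega$ and $K\ge|\lambda|$ cover $\omega$. Two intersecting balls cannot satisfy different alternatives of Proposition~\ref{propMeasure}. Since $\omega$ is connected and $u\not\equiv0$, the second alternative holds in all of them. This is (i), and Proposition~\ref{propDimension} gives (iii).

Locally, $\Sigma$ is the set where the Newtonian potential of a nonnegative $L^p$ function is infinite. It is thus polar if $p=1$, and it has zero $W^{2,p}$ capacity if $p>1$ \cite[Section~2.3]{AH}. Since $2p<N$, sets of dimension zero also have zero capacity \cite[Section~5.1]{AH}. Hence (iii) implies (ii).
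\end{proof}

\begin{proof}[Proof of Corollary~\ref{corBaire}]
Let $P$ be a ball with rational center and radius such that $2P\Subset\Omega$, and let $k\ge1$ be an integer. Let $\mathcal F_{P,k}$ be the set of $W\in C(\Omega)$ such that, for some $|\lambda|\le k$, the equation $Lu+(V+W)u=\lambda u$ has a solution in $2P$ with
\[
|u|\le1,\qquad\int_P|u|\ge\frac1k,\qquad|P\cap\{u=0\}|\ge\frac1k .
\]
If (i) fails for $W$, then $W$ lies in one of these countably many sets, by the connectedness of $\omega$. The three conditions are preserved under almost everywhere convergence. By the Caccioppoli inequality and Rellich's theorem, $\mathcal F_{P,k}$ is therefore closed under locally uniform convergence.

Let $W_0\in C^\infty(\Omega)$ and let $j$ be an integer. Apply Theorem~\ref{thmMain} to $V+W_0$, with $\kappa>j$ and $\phi$ small. This gives $W_0+W_\xi\notin\mathcal F_{P,k}$, with $W_\xi$ as small as we wish in $C^j$. The same is true if \eqref{eqW} is truncated at a sufficiently fine generation, and the truncated sum is smooth. So $\mathcal F_{P,k}\cap C^\infty(\Omega)$ is closed and nowhere dense in $C^\infty(\Omega)$. We conclude by Baire's theorem.
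\end{proof}

Once zeros of infinite order are under control, the nodal set is handled by the classical method of polynomial expansions \cite{CF}. We include the argument because our potential is only integrable.

\begin{proof}[Proof of Corollary~\ref{corNodal}]
Let $q=V+W_\xi-\lambda$. We discard $Z_\infty(u)$ and the points $x$ where the bound
\[
\int_{B(x;r)}|q|=O(r^{N-3/2})
\]
fails. Both sets are $\cH^{N-1}$-null. Let $x$ be one of the remaining zeros, say $x=0$.

Suppose that $\sup_{B(0;r)}|u|=O(r^a)$, as is the case for $a=0$. Choose a noninteger $a'\in[a+\frac14,a+\frac12]$ and let $d=\lfloor a'\rfloor$. Then $\int_{B(0;r)}|qu|=O(r^{N-2+a'})$. Let $\Phi_d(y,z)$ be the Newtonian kernel minus its Taylor polynomial of degree $d$ at $y=0$. We have
\[
\fint_{B(0;r)}|\Phi_d(y,z)|\dif y\le C|z|^{2-N}\min\big\{(r/|z|)^d,(r/|z|)^{d+1}\big\}.
\]
Let $w(y)=\int\Phi_d(y,z)\,q(z)u(z)\dif z$, the integral being over a small ball around $0$. Summation over dyadic annuli gives $\fint_{B(0;r)}|w|=O(r^{a'})$. Since $u+w$ is harmonic near $0$, there is a polynomial $P$ of degree at most $d$ with
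\[
\fint_{B(0;r)}|u-P|=O(r^{a'}).
\]
If $P=0$, local boundedness allows us to start again with $a'$ in place of $a$. The process stops, since $x\notin Z_\infty(u)$. Hence there is a nonzero homogeneous polynomial $P_x$, of degree $m\ge1$, such that $r^{-m}u(x+r\,\cdot)\to P_x$ in $L^1_{\rm loc}$.

For integers $m,M\ge1$, let $E_{m,M}$ be the set of such points $x$ for which $P_x$ has degree $m$ and $\fint_{B(x;r)}|u|\le Mr^m$ for all $r\le1/M$. These sets cover the remaining zeros. Suppose that $x_k\to x$ within $E_{m,M}$ and that $(x_k-x)/|x_k-x|\to e$. Rescaling by $|x_k-x|$, we see that $P_x$ vanishes to order $m$ at $e$. Thus $\partial_eP_x=0$, which confines $e$ to a hyperplane. A set whose tangent cone at each of its points lies in a hyperplane is covered by countably many Lipschitz hypersurfaces \cite[Chapter~15]{Ma}.
\end{proof}

\section{Prescribing zeros of infinite order}\label{secSharp}

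No bounded perturbation, random or not, can lower the dimension $N-2p$ given by Theorem~\ref{thmMain}.

\begin{proposition}
Let $1\le p<\frac N2$ and $0<s<N-2p$. There exist a compact set $F\subset\R^N$ of dimension $s$ and a nonnegative $V\in L^p_{\rm loc}(\R^N)$ with the following property. For every bounded $W$, every solution of $Lu+(V+W)u=0$ in a neighborhood of $F$ satisfies $F\subset Z_\infty(u)$.
\end{proposition}

This applies, for instance, to all Dirichlet eigenfunctions of $L+V+W_\xi$ in a ball containing $F$.

\begin{proof}
Let $F$ be a self-similar Cantor set of dimension $s$. Its $r$-neighborhood has measure at most $Cr^{N-s}$ for $r\le1$. Choose $\delta>0$ with $(2+\delta)p<N-s$. Then $V=\dist(\cdot,F)^{-2-\delta}$ belongs to $L^p_{\rm loc}$. For $x\in F$ and small $r$, we have $V+W\ge\frac12r^{-2-\delta}$ in $B(x;r)$. By \eqref{eqMoser},
\[
\fint_{B(x;r/2)}u^2\le Cr^\delta\fint_{B(x;r)}u^2 .
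\]
Iterating, we see that these averages decay faster than every power of $r$.
\end{proof}

\end{document}
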